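\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\Part}{\mathfrak{P}}
\newcommand{\proba}{\mathbb{P}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lle}{[\![}
\newcommand{\rre}{]\!]}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{examples}{Examples}

\begin{document}

\title[Universality of the Plancherel measure in conjugacy classes]{Kerov's central limit theorem and the universality of the Plancherel measure in conjugacy classes}
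\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Robinson--Schensted insertion tableau of a uniform element of a conjugacy class of $\sym_n$ is asymptotically Plancherel distributed \emph{in total variation}, provided that the class has few cycles shorter than an absolute constant. The number of cycles may be proportional to $n$. Kerov's central limit theorem, and every other limit theorem in law for the Plancherel measure, therefore holds in these classes. More generally, the result holds for any random permutation whose Fourier coefficients are small enough in operator norm. The proof combines a commutation property of Schensted insertion with harmonic analysis on $\sym_n$.
\end{abstract}
\maketitle

The Robinson--Schensted correspondence sends a permutation $\sigma\in\sym_n$ to a pair $(P(\sigma),Q(\sigma))$ of standard tableaux with a common shape $\lambda(\sigma)$. If $\pi$ is uniform in $\sym_n$, then
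$$\proba[P(\pi)=T]=\frac{\dim\lambda}{n!}$$
for each standard tableau $T$ of shape $\lambda$, and $\lambda(\pi)$ follows the \textbf{Plancherel measure}. The fluctuations of this diagram are gaussian on the global scale (\cite{Ker93a}, \cite{IO02}). They are governed by the discrete sine process in the bulk, and by the Airy process at the edge (\cite{BDJ99}, \cite{BOO00}, \cite{Oko00}, \cite{Joh01}). In \cite{Mel10}, P.-L. M\'eliot found Kerov's gaussian process again under Schur--Weyl measures, noted that his computation did not explain the coincidence, and asked how far this universality goes. The general theories of global fluctuations, such as \cite{Sni06} and \cite{BG18}, apply to measures whose observables can be computed from characters. This paper deals with random diagrams for which no such formula is known. The main example is $\lambda(\sigma)$, with $\sigma$ uniform in a \textbf{conjugacy class}.\bigskip

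The universality problem for this model was raised by M. S. Kammoun. He obtained the Airy fluctuations for permutations with $o(n^{1/6})$ cycles, by merging all the cycles and bounding the resulting change of the shape (\cite{Kam18}, \cite{Kam22}). That method cannot give a fluctuation which is smaller than the error made by the merging. For general cycle types, the limit shape is due to V. Dubach \cite{Dub24}, and large deviations are studied in \cite{GK23}. To our knowledge, none of the Plancherel fluctuation theorems was known for classes with a linear number of cycles, and closeness in total variation was not known even for $n$-cycles. We prove that there are absolute constants $\eps>0$ and $k_0$ with the following property. \emph{If at most $n^{\eps/3}$ points of $\sigma$ lie in cycles shorter than $k_0$, then}
$$\dtv\big(P(\sigma),P(\pi)\big)=O(n^{-\eps}).$$
This concerns the whole tableau and not only its shape, so it covers all scales at once. Conjugacy plays no role in the proof beyond the bound $\|\esper[\rho^\mu(\sigma)]\|\le(\dim\mu)^{-1+\eps}$ on the Fourier coefficients, and our main result, Theorem \ref{main} in \S\ref{final}, is stated under this hypothesis. For Kerov's theorem one can allow $o(\sqrt n)$ short cycles, see Corollary \ref{kerov}. Our value of $k_0$ is very large. We expect that $k_0=3$ is enough, but we do not prove it.\bigskip

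The reason for this universality is that the insertion tableau ignores a large part of the permutation. We show in \S\ref{insertion} and \S\ref{sorting} that most blocks of $n^{1/200}$ consecutive letters can be rearranged at will without changing $P(\sigma)$. The estimate behind this is a quantitative form of the asymptotic determinism of insertion found by D. Romik and P. \'Sniady \cite{RS15}. Its proof uses an idea of M. Marciniak and P. \'Sniady \cite{MS24}, who compute the moments of insertion thresholds by inserting monotone sequences. We then show in \S\ref{core} that forgetting the order inside these blocks gains a power of $\dim\mu$ in every non-trivial isotypic component. The difficulty there is that the set of blocks which may be rearranged depends on the permutation. The conclusion follows by the Fourier method of \cite{DS81}. The classical results that we need are recalled in \S\ref{tableaux} and \S\ref{flat}.\bigskip

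\section{Insertion tableaux of random permutations}\label{tableaux}

All our words have distinct real letters. A permutation $\tau$ is identified with the word $\tau(1)\cdots\tau(n)$, so that multiplication on the right rearranges the positions. The \textbf{row insertion} $T\leftarrow x$ puts $x$ in the first row of the tableau $T$, in place of the smallest entry larger than $x$. The displaced entry is inserted in the same way in the second row, and so on, until some entry lands at the end of a row. The box in row $i$ and column $j$ has \textbf{content} $j-i$, and we denote by $c_T(x)$ the content of the box created by $T\leftarrow x$. Inserting the letters of a word $w$ from left to right in the empty tableau gives $P(w)$. We shall use the following facts, see \cite[Chapters 1--4]{Ful97}.
\begin{enumerate}
\item[(R1)] If $P(w)=P(w')$, then $P(uwv)=P(uw'v)$.
\item[(R2)] If $x$ and then $y$ are inserted in a tableau, the second new box has a larger content than the first one if $x<y$, and a smaller content if $x>y$.
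\item[(R3)] $Q(\tau)=P(\tau^{-1})$ for every permutation $\tau$.
\item[(R4)] (Greene) The first $k$ rows, respectively columns, of $P(w)$ contain as many boxes as the largest union of $k$ increasing, respectively decreasing, subsequences of $w$.
\end{enumerate}

If $x_1,x_2,\ldots$ are independent and uniform in $[0,1]$, the shapes of the tableaux $P(x_1\cdots x_m)$ form a Markov chain, the \textbf{Plancherel growth process}. It goes from $\lambda$ to a diagram $\nu\supset\lambda$ with one more box with probability $\dim\nu/(|\nu|\dim\lambda)$. The law $\kappa_\lambda$ of the content of the added box is the \textbf{transition measure} of $\lambda$. By \cite{Ker93b},
\begin{equation}\label{stieltjes}
G_\lambda(z):=\int\frac{\kappa_\lambda(dx)}{z-x}=\frac{\prod_j(z-b_j)}{\prod_i(z-a_i)},
\end{equation}
where the $a_i$ are the contents of the boxes that can be added to $\lambda$, and the $b_j$ those of the boxes that can be removed.

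Let $\Part_n$ be the set of partitions of $n$. For $\lambda\in\Part_n$, we write
$$\lambda^*(s)=|s|+\frac{2}{\sqrt n}\sum_{\square\in\lambda}\big(1-|s\sqrt n-c(\square)|\big)_+$$
for the rescaled profile, where $c(\square)$ is the content. The limit shape $\Omega(s)$ equals $\frac2\pi\big(s\arcsin\frac s2+\sqrt{4-s^2}\big)$ for $|s|\le2$, and $|s|$ otherwise. The Chebyshev polynomials $U_k$ are normalized by $U_k(2\cos\theta)=\sin((k+1)\theta)/\sin\theta$.

\begin{theorem}[Fluctuations under the Plancherel measure]\label{plancherel}
Let $\lambda\in\Part_n$ be Plancherel distributed. The following convergences hold in finite-dimensional laws.
\begin{enumerate}
\item[(i)] \textup{(\cite{Ker93a}, \cite{IO02})} The variables $\frac{\sqrt n}{2}\int_\R U_k(s)\,(\lambda^*(s)-\Omega(s))\,ds$, $k\ge1$, converge to independent centered gaussian variables with variances $1/(k+1)$.
\item[(ii)] \textup{(\cite{BOO00}, \cite{Oko00}, \cite{Joh01})} The variables $n^{-1/6}(\lambda_k-2\sqrt n)$, $k\ge1$, converge to the ordered points of the Airy point process.
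\end{enumerate}
\end{theorem}

\begin{examples}
These statements cannot hold in every conjugacy class. By (R4), the first row of $\lambda(\sigma)$ is at least as long as the number of fixed points of $\sigma$. If $\sigma$ is an involution without fixed points, then all the columns of $\lambda(\sigma)$ have even length, and the edge fluctuations are different \cite{BR01}. So some restriction on short cycles is necessary.
\end{examples}

\section{Flat random permutations}\label{flat}

From now on $\pi$ is uniform in $\sym_n$, and
$$\eps=10^{-6},\qquad k_0=3/\eps.$$
We assume that $n$ is larger than a suitable absolute constant. Unless otherwise stated, the constants in the $O(\cdot)$ are absolute. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of functions on $\sym_n$ refer to the uniform probability. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.

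For $\mu\in\Part_n$, let $\rho^\mu$ be the irreducible representation of label $\mu$, realized by orthogonal matrices on a real space $V_\mu$. To an endomorphism $A$ of $V_\mu$ we attach the function $F_A(\tau)=\tr(A\rho^\mu(\tau))$. Functions attached to different partitions are orthogonal, and $\|F_A\|_2^2=\|A\|_{\HS}^2/\dim\mu$. In particular, for an orthogonal projection $E$,
\begin{equation}\label{rank}
\|F_{EA}\|_2^2\le\frac{\rk E}{\dim\mu}\,\|A\|^2.
\end{equation}
If $H$ is a subgroup of $\sym_n$, let $\Theta_H$ be the orthogonal projection onto the $H$-invariant vectors of $V_\mu$. Then
\begin{equation}\label{average}
\frac1{|H|}\sum_{h\in H}F_A(\tau h)=F_{\Theta_HA}(\tau).
\end{equation}
When $H$ is the pointwise stabilizer of a set $X\subset\lle1,n\rre$, we write $J_X$ for $\Theta_H$. The value $F_{J_XA}(\tau)$ depends only on the restriction $\tau|_X$.

We call a random permutation $\sigma\in\sym_n$ \textbf{flat} if
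$$\big\|\esper[\rho^\mu(\sigma)]\big\|\le(\dim\mu)^{-1+\eps}\qquad\text{for all }\mu\in\Part_n.$$
The uniform permutation is flat. If $\sigma$ is flat, so are $\sigma^{-1}$ and $\tau\sigma\tau'$ for any fixed $\tau,\tau'$. By Fourier inversion, the density $\psi(\tau)=n!\,\proba[\sigma=\tau]$ of a flat permutation can be written as
\begin{equation}\label{density}
\psi=1+\sum_{\mu\ne(n)}F_{A_\mu},\qquad A_\mu\in\operatorname{End}(V_\mu),\quad\|A_\mu\|\le(\dim\mu)^\eps.
\end{equation}

\begin{theorem}[Estimates on the irreducible characters]\label{shalev}\leavevmode
\begin{enumerate}
\item[(i)] \textup{(\cite{LiS04})} For each fixed $s>0$, $\sum_{\mu\in\Part_n}(\dim\mu)^{-s}=2+O_s(n^{-s})$.
\item[(ii)] \textup{(\cite[Theorem 1.1]{LaS08})} For $\tau\in\sym_n$, let $N_k$ be the number of points in cycles of length at most $k$, and define $e_1,e_2,\ldots\ge 0$ by $n^{e_1+\cdots+e_k}=\max(1,N_k)$. For every $\delta>0$ and all $n\ge n_0(\delta)$,
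$$|\tr\rho^\mu(\tau)|\le(\dim\mu)^{\delta+\sum_ke_k/k}\qquad\text{for all }\tau\in\sym_n,\ \mu\in\Part_n.$$
\end{enumerate}
\end{theorem}

Let us call a cycle \textbf{short} if its length is less than $k_0$.

\begin{proposition}[Flatness of conjugacy classes]\label{classes}
If the elements of a conjugacy class have at most $n^{\eps/3}$ points in short cycles, then a uniform element of this class is flat.
\end{proposition}
\begin{proof}
By Schur's lemma, $\esper[\rho^\mu(\sigma)]$ is the scalar $\tr\rho^\mu(\tau)/\dim\mu$, where $\tau$ is any element of the class. We have $\sum_{k<k_0}e_k\le\eps/3$ and $\sum_ke_k=1$, so $\sum_ke_k/k\le2\eps/3$. Apply Theorem \ref{shalev}(ii) with $\delta=\eps/3$.
\end{proof}

The \textbf{level} of $\mu\in\Part_n$ is $r=n-\mu_1$, and $\bar\mu\in\Part_r$ denotes $\mu$ without its first row. A standard tableau of shape $\mu$ is determined by the set of entries of $\bar\mu$ and by their relative order. Conversely, if $r\le n/2$, one can start the first row with $1,\ldots,r$ and fill $\bar\mu$ with any $r$ of the other entries. Hence
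\begin{equation}\label{dims}
\binom{n-r}{r}\dim\bar\mu\ \le\ \dim\mu\ \le\ \binom nr\dim\bar\mu\ \le\ n^r.
\end{equation}
For $r\le n/4$, the lower bound gives
\begin{equation}\label{dimlow}
\dim\mu\ge\frac{(n/2)^r}{r!}\,\dim\bar\mu.
\end{equation}
By the branching rule, $\rk J_X$ is the number of standard tableaux of skew shape $\mu/(n-|X|)$. So it vanishes if $|X|<r$, it equals $\dim\bar\mu$ if $|X|=r$, and it is always at most $\binom{|X|}{r}\dim\bar\mu$.

\begin{lemma}\label{marginal}
Let $\sigma$ be flat and let $|Y|\le\sqrt n$. If the condition $\tau\in\mathcal E$ depends only on $\tau|_Y$, then $\proba[\sigma\in\mathcal E]=O\big(\proba[\pi\in\mathcal E]^{1/2}\big)$.
\end{lemma}
\begin{proof}
The conditional expectation of $\psi$ given the restriction to $Y$ is $1+\sum_{\mu\ne(n)}F_{J_YA_\mu}$. Only the levels $r\le\sqrt n$ contribute. For these, \eqref{dims} and \eqref{dimlow} give
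$$\frac{\rk J_Y}{\dim\mu}\le\Big(\frac{2|Y|}{n}\Big)^r\le n^{-r/3}\le(\dim\mu)^{-1/3}.$$
By \eqref{rank} and Theorem \ref{shalev}(i), the conditional expectation has squared norm at most $\sum_\mu(\dim\mu)^{2\eps-1/3}=O(1)$. Conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{Some estimates around Schensted insertion}\label{insertion}

Two insertions commute as soon as they would create different boxes. The goal of this section is to show that in a random tableau this happens, with overwhelming probability, for all pairs of letters that are not too close.

\begin{lemma}\label{commute}
Let $T$ be a tableau. The function $c_T$, defined on the numbers which are not entries of $T$, is non-decreasing. If $c_T(x_1),\ldots,c_T(x_g)$ are distinct, then the tableau obtained by inserting $x_1,\ldots,x_g$ in $T$ does not depend on the order of the insertions.
\end{lemma}
\begin{proof}
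Let $x<y$. We prove by induction on the number of rows that $c_T(x)\le c_T(y)$, and that if the inequality is strict, then the two insertions commute and each of them creates the same box whether it is performed first or second.

Inserted separately, $x$ and $y$ would take places $i\le j$ in the first row. If $i=j$, they both land at the end of the row or both displace the same entry, so $c_T(x)=c_T(y)$. Suppose that $i<j$. Then $x$ displaces an entry $x'<y$, and neither insertion changes the place taken by the other one in the first row. If $y$ lands at the end of the row, its box has a larger content than that of $x$, and the other rows receive only $x'$ in both orders. Otherwise $y$ displaces an entry $y'>x'$, and the induction hypothesis applies to $x'$, $y'$ and the remaining rows.

It follows that after the insertion of some of the $x_i$, the others still have their original, distinct contents. So two consecutive insertions can always be exchanged.
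\end{proof}

For an interval $I$, bounded or not, let $I^h$ be its closed $h$-neighbourhood.

\begin{lemma}\label{stable}
If $\nu$ is obtained from $\lambda$ by adding at most $t$ boxes, then for every interval $I$ and every $h>0$,
$$\kappa_\lambda(I)\le\kappa_\nu(I^h)+2t/h^2\qquad\text{and}\qquad\kappa_\nu(I)\le\kappa_\lambda(I^h)+2t/h^2.$$
\end{lemma}
\begin{proof}
Suppose that $\nu$ has one more box than $\lambda$, with content $c$. By \eqref{stieltjes}, $G_\nu(z)=G_\lambda(z)\,(z-c)^2/((z-c)^2-1)$, that is,
$$G_\nu(z)-G_\lambda(z)=\int\frac{\kappa_\lambda(dx)}{(z-x)(z-c+1)(z-c-1)}.$$
The points $c\pm1$ are not atoms of $\kappa_\lambda$. Expanding in partial fractions, we get for any function $\phi$
$$\int\phi\,d\kappa_\nu-\int\phi\,d\kappa_\lambda=\int\phi[x,c-1,c+1]\,\kappa_\lambda(dx),$$
where the bracket is a second divided difference. There is a piecewise quadratic $\phi$ with $\one_I\le\phi\le\one_{I^h}$ whose derivative is $4/h^2$-Lipschitz. For this $\phi$, each added box changes the integral by at most $2/h^2$.
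\end{proof}

\begin{proposition}[Separation of letters by a random tableau]\label{separation}
Let $T=P(x_1\cdots x_M)$, where the $x_i$ are independent and uniform in $[0,1]$. For $M$ large enough, with probability at least $1-\exp(-M^{1/80})$, one has $c_T(x)\ne c_T(y)$ for all $x,y\in[0,1]$ which are not entries of $T$ and satisfy $|x-y|\ge M^{-1/9}$.
\end{proposition}
\begin{proof}
Put $h=M^{1/4}$ and $t=\lfloor M^{1/8}\rfloor$, so that $2t/h^2\le1/h$. Let $\lambda$ be the shape of $T$. We insert $t$ further independent uniform letters, and call $c_1,\ldots,c_t$ the contents of the new boxes.

\emph{Step 1: the transition measure is diffuse.} A given sequence of contents, when it can be added to $\lambda$, produces a diagram $\nu(\lambda)$, and the map $\lambda\mapsto\nu(\lambda)$ is injective. By the Cauchy--Schwarz inequality, the probability that $(c_1,\ldots,c_t)$ equals this sequence is
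$$\sum_\lambda\frac{\dim\lambda\,\dim\nu(\lambda)}{(M+t)!}\le\sqrt{\frac{M!}{(M+t)!}}\le h^{-2t}.$$
Let $I$ be an interval of length $2h$. Since $I^h$ contains at most $5h$ integers, the probability that all the $c_i$ lie in $I^h$ is at most $(5/h)^t$. If $\kappa_\lambda(I)>11/h$, then by Lemma \ref{stable} the conditional probability of this event given $\lambda$ is at least $(10/h)^t$. Therefore
$$\proba[\kappa_\lambda(I)>11/h]\le2^{-t}.$$
Apply this to the intervals $[jh,(j+2)h]$ with $|j|\le M+2$. Outside an event of probability $O(M2^{-t})$, every interval of length $h$ has $\kappa_\lambda$-mass at most $11/h$. We condition from now on on such a $\lambda$, and we set
$$\Phi(u)=\kappa_\lambda\big((-\infty,u]\big),\qquad\gamma=12/h.$$
By Lemma \ref{stable}, the distribution function of $\kappa_\nu$ is uniformly within $\gamma$ of $\Phi$ for every $\nu$ obtained from $\lambda$ by adding at most $t$ boxes.

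\emph{Step 2: moments of the thresholds.} For an integer $u$, let $D(u)$ be the length of the set $\{x\in[0,1]:c_T(x)\le u\}$. Given $T$, with probability $D(u)^t/t!$ the $t$ new letters lie in this set and decrease. In that case $u\ge c_1>\cdots>c_t$ by (R2). Hence
$$\esper[D(u)^t\mid\lambda]\le t!\ \proba[u\ge c_1>\cdots>c_t\mid\lambda].$$
The right-hand side involves only the growth process started at $\lambda$. We may generate it from independent uniform variables $v_1,\ldots,v_t$, taking for $c_i$ the $v_i$-quantile of the current transition measure. Then
$$\Phi(c_i-1)-\gamma<v_i\le\Phi(c_i)+\gamma.$$
On the event $u\ge c_1>\cdots>c_t$, we get $v_1\le\Phi(u)+\gamma$ and $v_{i+1}<v_i+2\gamma$. The numbers $v_i+2\gamma(t-i)$ then form a decreasing sequence in $[0,\Phi(u)+2\gamma t]$. Computing the volume of the set of such sequences, we find
$$\esper[D(u)^t\mid\lambda]\le(\Phi(u)+2\gamma t)^t.$$
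The same argument with increasing letters gives
$$\esper[(1-D(u))^t\mid\lambda]\le(1-\Phi(u)+2\gamma t)^t.$$

\emph{Step 3: conclusion.} Let $\delta=M^{-1/9}/3$, which is larger than $2\gamma t$. If $\Phi(u)+\delta>1$, then $D(u)<\Phi(u)+\delta$. Otherwise, by Markov's inequality and since $2\gamma t^2\le24$,
$$\proba[D(u)\ge\Phi(u)+\delta\mid\lambda]\le(1-\delta+2\gamma t)^t\le e^{24-t\delta}.$$
The lower tail satisfies the same bound. So outside an event of conditional probability $O(Me^{-t\delta})$, we have $|D(u)-\Phi(u)|<\delta$ for all integers $|u|\le M+1$. Each level set of $c_T$ then has length
$$D(u)-D(u-1)\le2\delta+11/h<M^{-1/9}.$$
As $c_T$ is monotone, this is the required property. Finally $t\delta\sim M^{1/72}/3$, so the two exceptional events have total probability at most $\exp(-M^{1/80})$.
\end{proof}

\section{Sorting a permutation by blocks}\label{sorting}

We set
$$g=\lfloor n^{1/200}\rfloor,\qquad M=g^{100}\le\sqrt n,\qquad q=\lfloor(n-M)/g\rfloor,$$
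and we consider the \textbf{blocks} of positions $B_i=\lle M+(i-1)g+1,\,M+ig\rre$ for $1\le i\le q$. The \textbf{window} $W_i$ consists of the $M$ positions just before $B_i$. The block $B_i$ is \textbf{bad} for $\tau\in\sym_n$ if two elements of $\tau(B_i)$ are at distance less than $ng^{-11}$, and \textbf{good} otherwise. We write $\Bad(\tau)\subset\lle1,q\rre$ for the set of indices of the bad blocks, and
$$\mathcal T=\{\tau\in\sym_n:|\Bad(\tau)|\le n/g^4\}.$$
Finally, $\tau^\sharp$ is the word obtained from $\tau$ by putting the letters of each good block in increasing order. Rearranging the letters inside the blocks does not change $\Bad(\tau)$.

\begin{lemma}\label{badblocks}
Let $|X|\le n/g^3$, and consider $j\le n/g^3$ blocks, each containing at most one point of $X$. Conditionally on $\pi|_X$, the probability that all these blocks are bad for $\pi$ is at most $g^{-8j}$.
\end{lemma}
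\begin{proof}
Reveal the missing values of $\pi$ on these blocks one at a time, block after block. At every stage at least $n/2$ values are still available. So a new value falls at distance less than $ng^{-11}$ from a known value of its own block with conditional probability at most $4g^{-10}$. Given what precedes, each block is bad with probability at most $4g^{-9}\le g^{-8}$.
\end{proof}

\begin{proposition}[Sorting does not change the tableau]\label{sort}
If $\sigma$ is flat, then
$$\proba[P(\sigma^\sharp)\ne P(\sigma)]=O(1/n)\qquad\text{and}\qquad\proba[\sigma\notin\mathcal T]=O(1/g).$$
\end{proposition}
\begin{proof}
Call a word $w$ with letters in $\lle1,n\rre$ \emph{separating} if $c_{P(w)}(a)\ne c_{P(w)}(b)$ for all $a,b\in\lle1,n\rre$ which do not occur in $w$ and satisfy $|a-b|\ge ng^{-11}$.

The word $\pi|_{W_i}$ has the law of $\lceil nx_1\rceil\cdots\lceil nx_M\rceil$, with independent uniform $x_j$, conditioned on its letters being distinct. The conditioning event has probability at least $1/2$. An integer $a$ which is not in this word compares with its letters as $(a-\frac12)/n$ compares with the $x_j$. Since $g^{-11}\ge M^{-1/9}$, Proposition \ref{separation} shows that $\pi|_{W_i}$ fails to be separating with probability at most $2\exp(-M^{1/80})$. By Lemma \ref{marginal} and a union bound, all the words $\sigma|_{W_i}$ are separating with probability $1-O(1/n)$.

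Suppose that they are, and sort the good blocks one after the other from right to left. When a good block $B_i$ is sorted, its window has not been modified yet. By Lemma \ref{commute}, the insertion tableau of the factor in positions $W_i\cup B_i$ does not change. By (R1), neither does the tableau of the whole word. This proves the first estimate.

By Lemmas \ref{badblocks} and \ref{marginal}, each block is bad for $\sigma$ with probability $O(g^{-4})$. So $\esper|\Bad(\sigma)|=O(n/g^5)$, and Markov's inequality gives the second estimate.
\end{proof}

\section{Fourier coefficients and the sorting projection}\label{core}

For $S\subset\lle1,q\rre$, let $H_S=\prod_{i\notin S}\sym(B_i)$. The fibre of the map $\tau\mapsto\tau^\sharp$ through $\tau$ is the coset $\tau H_{\Bad(\tau)}$. Let $\Pi$ be the operator which averages a function over these fibres. By \eqref{average},
\begin{equation}\label{pi}
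\Pi F_A(\tau)=F_{\Theta_{H_S}A}(\tau)\qquad\text{with }S=\Bad(\tau).
\end{equation}
If $|S|\le n/g^3$, then the number of orbits of $H_S$ on $\lle1,n\rre$ is at most
\begin{equation}\label{orbits}
q+|S|g+M+g\le2n/g.
\end{equation}
We first bound the number of invariants of such a group.

\begin{lemma}\label{kostka}
Let $H$ be a Young subgroup of $\sym_n$ with at most $2n/g$ orbits, and let $\mu$ have level $r\ge1$. If $\Theta_H\ne0$ on $V_\mu$, then $\mu$ has at most $2n/g$ rows, and
$$\dim\mu\ge2^{\lfloor\min(r,\,n/20)\rfloor},\qquad\rk\Theta_H\le(\dim\mu)^{1-1/2000}.$$
\end{lemma}
\begin{proof}
Put $\ell=\lfloor2n/g\rfloor$. By Young's rule, $K=\rk\Theta_H$ is the number of semistandard tableaux of shape $\mu$ with entries in $\lle1,\ell\rre$ and a prescribed weight. In particular $\mu$ has at most $\ell$ rows.

Let $t=\lfloor\min(r,n/20)\rfloor$. If $\mu_1\ge2t$, then $\mu$ contains a diagram with a first row of length $2t$ and $t$ other boxes, so $\dim\mu\ge\binom{2t}{t}\ge2^t$ by \eqref{dims}. Otherwise all the hook lengths are at most $2t+\ell\le n/8$, and $\dim\mu\ge(8/e)^n\ge2^t$.

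We now bound $K$. For $\beta\in\Part_b$, the hook-content formula shows that the number $s_\beta(1^\ell)$ of semistandard tableaux of shape $\beta$ with entries in $\lle1,\ell\rre$ satisfies
\begin{equation}\label{hookcontent}
s_\beta(1^\ell)\le\dim\beta\ \frac{(\ell+\beta_1)^b}{b!}.
\end{equation}

Suppose first that $r\le ng^{-1/5}$. A tableau of given weight is determined by its rows other than the first, so $K\le s_{\bar\mu}(1^\ell)$. By \eqref{hookcontent}, \eqref{dimlow} and \eqref{dims},
$$\frac{K}{\dim\mu}\le\Big(\frac{2(\ell+r)}{n}\Big)^r\le(4g^{-1/5})^r\le n^{-r/2000}\le(\dim\mu)^{-1/2000}.$$

Suppose next that $r>ng^{-1/5}$, so that $\log\dim\mu\ge\frac12ng^{-1/5}$. Let $\alpha$ consist of the rows of $\mu$ longer than $ng^{-1/2}$, and let $\beta$, of size $b$, consist of the other rows. Then $K\le s_\alpha(1^\ell)\,s_\beta(1^\ell)$. There are at most $\sqrt g$ rows in $\alpha$, and each can be filled in at most $(n+1)^\ell$ ways. Hence
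$$s_\alpha(1^\ell)\le(n+1)^{2n/\sqrt g}=(\dim\mu)^{o(1)}.$$
If $b\le ng^{-1/4}$, then also $s_\beta(1^\ell)\le n^b=(\dim\mu)^{o(1)}$. If $b>ng^{-1/4}$, then \eqref{hookcontent} gives
$$s_\beta(1^\ell)\le\dim\beta\,(6g^{-1/4})^b\le\dim\beta\ n^{-b/1000}\le(\dim\mu)^{1-1/1000},$$
because $\dim\beta\le n^b$ and $\beta\subset\mu$. In both cases $K\le(\dim\mu)^{1-1/2000}$.
\end{proof}

\begin{proposition}[Contraction of the isotypic components]\label{contraction}
For every $\mu\ne(n)$ and every endomorphism $A$ of $V_\mu$,
$$\|\one_{\mathcal T}\,\Pi F_A\|_2\le(\dim\mu)^{-5\eps}\,\|A\|.$$
For $\mu=(1^n)$, the left-hand side vanishes.
\end{proposition}
\begin{proof}
We may assume that $\|A\|=1$. Let $r$ be the level of $\mu$.\medskip

\emph{High levels: $r>n/g^3$.} We sum over the possible values of $\Bad(\tau)$. By \eqref{pi} and \eqref{rank},
$$\|\one_{\mathcal T}\,\Pi F_A\|_2^2\le\sum_{|S|\le n/g^4}\frac{\rk\Theta_{H_S}}{\dim\mu}.$$
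Lemma \ref{kostka} applies to each $H_S$ by \eqref{orbits}. If all the ranks are zero, as happens for $\mu=(1^n)$, there is nothing to prove. Otherwise $\dim\mu\ge2^{\lfloor n/g^3\rfloor}$, so the number of terms is at most $n^{n/g^4}=(\dim\mu)^{o(1)}$. Each term is at most $(\dim\mu)^{-1/2000}$, and the sum is at most $(\dim\mu)^{-10\eps}$.\medskip

\emph{Low levels: $1\le r\le n/g^3$.} Here the union bound is too costly, and we use a decomposition of Hoeffding--Efron--Stein type. Put $\Theta_i=\Theta_{\sym(B_i)}$ and
$$E_S=\prod_{i\in S}(1-\Theta_i)\prod_{i\notin S}\Theta_i.$$
These are mutually orthogonal projections with sum $1$, and $\Theta_{H_{S'}}=\sum_{S\subset S'}E_S$. On each coset $\tau H_\emptyset$, the set $\Bad$ is constant, and the functions $F_{E_SA}$ are pairwise orthogonal by \eqref{average}. Therefore
\begin{equation}\label{hoeffding}
\|\Pi F_A\|_2^2=\sum_S\esper\big[\one_{S\subset\Bad(\pi)}\,F_{E_SA}(\pi)^2\big].
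\end{equation}

In what follows, $X$ ranges over the subsets of $\lle1,n\rre$ with $r$ elements. The sum of the $J_X$ commutes with $\sym_n$, so it is a scalar. Taking traces and using \eqref{dims},
\begin{equation}\label{frame}
\sum_XJ_X=\omega,\qquad\omega=\binom nr\frac{\dim\bar\mu}{\dim\mu}\ge1.
\end{equation}
Say that $X$ \emph{covers} $S$ if it meets $B_i$ for every $i\in S$. If $X$ misses $B_i$, then $J_X=J_X\Theta_i=\Theta_iJ_X$. So $J_XE_S=E_SJ_X=0$ unless $X$ covers $S$. In particular, $E_S=0$ for $|S|>r$. Put $\eta=1/400$. We split \eqref{hoeffding} according to the size $s$ of $S$.\medskip

(a) \emph{The terms with $s\le(1-\eta)r$ have small rank.} By \eqref{frame}, the range of $E_S$ is spanned by the spaces $E_SJ_XV_\mu$, where $X$ covers $S$. Each of them has dimension at most $\dim\bar\mu$. It depends only on the $H_S$-orbit of $X$, because $E_S\,\rho^\mu(h)=E_S$ for $h\in H_S$. Such an orbit is specified by one point in each block indexed by $S$, together with a multiset of $r-s$ orbits of $H_S$ on $\lle1,n\rre$. By \eqref{orbits}, and since $r\le n/g$,
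$$\rk E_S\le\dim\bar\mu\ g^s\,\frac{(3n/g)^{r-s}}{(r-s)!}.$$
There are at most $(n/g)^s/s!$ sets $S$ of size $s$. By \eqref{rank} and \eqref{dimlow}, the terms considered contribute at most
$$\sum_{|S|\le(1-\eta)r}\frac{\rk E_S}{\dim\mu}\le2^r\sum_{s\le(1-\eta)r}\binom rs\Big(\frac3g\Big)^{r-s}\le4^r\Big(\frac3g\Big)^{\eta r}.$$

(b) \emph{The terms with $(1-\eta)r<s\le r$ require many blocks to be bad.} Fix such an $S$. By \eqref{frame},
$$F_{E_SA}=\frac1\omega\sum_{X\text{ covers }S}F_{J_XE_SA},$$
and the sum has at most $g^sn^{r-s}\le g^{2r}$ terms. The term indexed by $X$ depends only on $\pi|_X$. Among the blocks indexed by $S$, at least $2s-r\ge r/2$ contain exactly one point of $X$. By Lemma \ref{badblocks},
$$\proba\big[S\subset\Bad(\pi)\ \big|\ \pi|_X\big]\le g^{-4r}.$$
Moreover, $\sum_X\|J_XE_SA\|_{\HS}^2=\omega\,\|E_SA\|_{\HS}^2$. The Cauchy--Schwarz inequality then gives
$$\esper\big[\one_{S\subset\Bad(\pi)}\,F_{E_SA}(\pi)^2\big]\le\frac{g^{2r}g^{-4r}}{\omega^2}\sum_X\|F_{J_XE_SA}\|_2^2\le g^{-2r}\,\|F_{E_SA}\|_2^2.$$
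Since $\sum_S\|F_{E_SA}\|_2^2=\|F_A\|_2^2\le1$, these terms contribute at most $g^{-2r}$.\medskip

Finally $g^\eta\sim n^{1/80000}$ and $10\eps<1/80000$. Adding (a) and (b), we obtain
$$\|\Pi F_A\|_2^2\le4^r(3/g)^{\eta r}+g^{-2r}\le n^{-10\eps r}\le(\dim\mu)^{-10\eps}.\qedhere$$
\end{proof}

\section{Universality of the Plancherel measure and of Kerov's theorem}\label{final}

\begin{theorem}[Universality in total variation]\label{main}
Let $\eps=10^{-6}$. Let $\sigma$ be a random element of $\sym_n$ such that
$$\big\|\esper[\rho^\mu(\sigma)]\big\|\le(\dim\mu)^{-1+\eps}\qquad\text{for all }\mu\in\Part_n,$$
and let $\pi$ be uniform. Then, with absolute constants,
$$\dtv\big(P(\sigma),P(\pi)\big)=O(n^{-\eps})\qquad\text{and}\qquad\dtv\big(Q(\sigma),Q(\pi)\big)=O(n^{-\eps}).$$
In particular, the law of $\lambda(\sigma)$ is within $O(n^{-\eps})$ of the Plancherel measure. These conclusions hold when $\sigma$ is uniform in a conjugacy class with at most $n^{\eps/3}$ points in cycles shorter than $k_0=3/\eps$.
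\end{theorem}
\begin{proof}
Both $\sigma$ and $\pi$ are flat, so Proposition \ref{sort} gives
$$\dtv\big(P(\sigma),P(\pi)\big)\le\dtv(\sigma^\sharp,\pi^\sharp)+O(1/n).$$
Let $\psi$ be the density of $\sigma$. The set $\mathcal T$ is a union of fibres of $\tau\mapsto\tau^\sharp$, so
$$2\,\dtv(\sigma^\sharp,\pi^\sharp)=\|\Pi(\psi-1)\|_1\le\|\one_{\mathcal T}\,\Pi(\psi-1)\|_2+\proba[\sigma\notin\mathcal T]+\proba[\pi\notin\mathcal T].$$
The two probabilities are $O(1/g)$ by Proposition \ref{sort}. By \eqref{density}, Proposition \ref{contraction} and Theorem \ref{shalev}(i),
$$\|\one_{\mathcal T}\,\Pi(\psi-1)\|_2\le\sum_{\mu\ne(n),\,(1^n)}(\dim\mu)^{-4\eps}=O(n^{-4\eps}).$$
This proves the estimate for $P$. Applied to the flat permutation $\sigma^{-1}$, it gives the estimate for $Q$ by (R3). The last assertion is Proposition \ref{classes}.
\end{proof}

\begin{examples}
The theorem applies to uniform $n$-cycles, and to products of $n/k$ disjoint $k$-cycles for any $k\ge k_0$ dividing $n$. For fixed $k$, the latter class is a fraction $n^{-(1+o(1))n/k}$ of the group. So the pair $(P(\sigma),Q(\sigma))$ is asymptotically singular with respect to the uniform law, although each of its components is asymptotically Plancherel distributed. The theorem also applies to $\tau\sigma$, where $\sigma$ is as above and $\tau$ is an arbitrary fixed permutation. In all these cases, every limit theorem in law for Plancherel diagrams or tableaux holds with the same centering and the same limit. This includes Theorem \ref{plancherel} and the discrete sine limit of \cite{BOO00}.
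\end{examples}

For the statistics of Theorem \ref{plancherel}, many more short cycles can be allowed, by merging them as in \cite{Kam18}.

\begin{corollary}[Kerov's central limit theorem in conjugacy classes]\label{kerov}
For each $n$, let $\sigma_n\in\sym_n$ be a random permutation whose law is invariant under conjugation, and let $m_n$ be its number of cycles shorter than $k_0$.
\begin{enumerate}
\item[(i)] If $m_n/\sqrt n\to0$ in probability, then $\lambda(\sigma_n)$ satisfies Kerov's central limit theorem, as stated in Theorem \ref{plancherel}(i).
\item[(ii)] If $m_n/n^{1/6}\to0$ in probability, then the first rows of $\lambda(\sigma_n)$ have the Airy fluctuations of Theorem \ref{plancherel}(ii).
\end{enumerate}
No assumption is made on the other cycles.
\end{corollary}
\begin{proof}
Choose a uniform point in each short cycle of $\sigma_n$, and multiply $\sigma_n$ on the right by a uniform cyclic permutation of the chosen points. This merges the short cycles into a single cycle. The resulting permutation $\tilde\sigma_n$ is invariant in law under conjugation and has at most one short cycle. Conditioning on its class and applying Theorem \ref{main}, we see that $\nu=\lambda(\tilde\sigma_n)$ is within $o(1)$ of the Plancherel measure in total variation.

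Put $\lambda=\lambda(\sigma_n)$. The words $\sigma_n$ and $\tilde\sigma_n$ differ in at most $m_n$ positions. By (R4),
\begin{equation}\label{greene}
\Big|\sum_{i\le k}(\lambda_i-\nu_i)\Big|\le m_n\qquad\text{for all }k,
\end{equation}
and the same holds for the columns. Thus $|\lambda_k-\nu_k|\le2m_n$, which proves (ii).

For (i), Theorem \ref{plancherel}(ii), its transpose and \eqref{greene} show that, with probability tending to $1$, both diagrams have at most $\ell=\lfloor3\sqrt n\rfloor$ rows and columns. Let $p$ be a polynomial and put
$$\phi(c)=\int_{-1}^1p\Big(\frac{c+u}{\sqrt n}\Big)(1-|u|)\,du.$$
The total variation of $\phi$ on $[-\ell,\ell]$ is $O_p(1)$, and
$$\frac{\sqrt n}{2}\int_\R p(s)\,(\lambda^*(s)-\nu^*(s))\,ds=\frac1{\sqrt n}\Big(\sum_{\square\in\lambda}\phi(c(\square))-\sum_{\square\in\nu}\phi(c(\square))\Big).$$
With $y_i(t)=t\lambda_i+(1-t)\nu_i-i$, the difference of the two sums equals
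$$\sum_{i\le\ell}\int_{\nu_i-i}^{\lambda_i-i}\phi(\lceil y\rceil)\,dy=\int_0^1\sum_{i\le\ell}(\lambda_i-\nu_i)\,\phi(\lceil y_i(t)\rceil)\,dt.$$
For each $t$, the sequence $y_i(t)$ is decreasing and lies in $[-\ell,\ell]$. Also $\sum_{i\le\ell}(\lambda_i-\nu_i)=0$. Summation by parts and \eqref{greene} bound the integrand by $O_p(m_n)$. So the linear statistics of $\lambda$ and $\nu$ differ by $O_p(m_n/\sqrt n)$, which tends to $0$ in probability.
\end{proof}

We have not tried to optimize $\eps$ and $k_0$. Theorem \ref{main} is false for every $\eps>1/2$, since involutions without fixed points then satisfy its hypothesis by Theorem \ref{shalev}(ii). Classes with a linear number of cycles of length between $3$ and $k_0$ are not covered by our results, and remain open.

\end{document}
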